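# The Erdős–Fuchs theorem is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $c>0$ we construct a set $A$ of nonnegative integers for which the number of pairs $(a,b)\in A^2$ with $a+b\le x$ is $cx+O(x^{1/4})$. The error term $o(x^{1/4})$ is known to be impossible, so this determines the exact order in the Erdős–Fuchs theorem. We also determine the optimal error exponent for $k$-fold sums with main term $cn^\beta$, for all $k\ge2$ and $0<\beta<k$.

## 1. Introduction

For $A\subseteq\mathbb N=\{0,1,2,\dots\}$, let $r_k(A,x)$ be the number of $(a_1,\dots,a_k)\in A^k$ with $a_1+\dots+a_k\le x$.

Erdős and Fuchs [6] proved in 1956 that $r_2(A,x)=cx+o(x^{1/4}(\log x)^{-1/2})$ is impossible for $c>0$. Jurkat (unpublished) and Montgomery and Vaughan [11] showed that $o(x^{1/4})$ is impossible. In the other direction, Ruzsa [14] answered a question of Vaughan by constructing a set with error $O(x^{1/4}\log x)$. The best previous bound, due to Yang and Zhao [17], is $O(x^{1/4}\sqrt{\log x})$. We close the gap.

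**Theorem 1.** *For every $c>0$ there is a set $A\subseteq\mathbb N$ with*
$$r_2(A,x)=cx+O(x^{1/4}).$$
*More generally, for $1\le\beta\le4/3$ there is a set with $r_2(A,x)=cx^\beta+O(x^{\beta/4})$.*

Our second result treats all $k$ and all growth rates.

**Theorem 2.** *Let $k\ge2$, $0<\beta<k$ and $c>0$. Put*
$$\alpha=\beta/k,\qquad \theta=(k-1)\,\alpha\,\max(1-\alpha,\tfrac12),$$
*and let $n\to\infty$ through the integers.*

*(a) No set $A\subseteq\mathbb N$ satisfies $r_k(A,n)=cn^\beta+o(n^\theta)$.*

*(b) There is a set $A\subseteq\mathbb N$ for which $r_k(A,n)-cn^\beta$ is $O(n^\theta)$ if $\beta<k/2$, and $O(n^\theta(\log n)^{(k-1)/2})$ if $\beta\ge k/2$.*

For $\beta=1$ and $k\ge3$, part (a) is due to Yan [16] and part (b), for one value of $c$, to Guo and Yan [7]. For general $\beta$, the previous exponents known to us are as follows, ignoring factors $n^{o(1)}$.

- Vaughan [15] (see also Hayashi [9]) obtained the lower bounds $\beta/2-1/4$ for $1/2<\beta<k/2$ and $\theta$ for $\beta\ge k/2$. Hayashi [8] obtained $(k-1)\alpha(1-\beta)/(1-\beta+\alpha)$ for $\beta<1$. These are smaller than $\theta$ whenever $\beta<k/2$.
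- Dai and Pan [2] gave the upper bound $\theta+(k-2)\alpha\min(\alpha,1/2)$.

We do not remove the logarithm in (b) outside the range of Theorem 1.

**Method.** The key idea of Yan [16] is to extract a $k$-th root of the generating-function identity, so that a small change in $F^k$ becomes a small change in $F$. Theorem 2(a) applies this idea directly.

The construction for Theorem 1 also involves extracting a root. A suitable random set has error $O(x^{1/4})$ apart from rare peaks, which have very small $L^2$ norm. We take a square root of the Fourier transform of minus these peaks, with random signs. This gives a small perturbation whose self-convolution cancels the peaks. The perturbation is carried by a reserve of mass that has not yet been turned into points. Doing so creates new noise, but its peaks are much rarer, and we iterate.

The iteration is in the spirit of de Leeuw, Kahane and Katznelson [5]. The use of local first-moment cancellation to control the linear term comes from [17].

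**Notation.** Fix $p=10^4$. We write $\|\cdot\|_\Omega$ for the $L^p$ norm of a random variable, and $\|\cdot\|_q$ for norms on $\mathbb R$, $\mathbb Z$ or $\mathbb T$. Also $e(t)=e^{2\pi it}$ and $\Delta_sF(x)=F(x+s)-F(x)$. We use two standard inequalities.

**(G)** (Maurey–Pisier [12].) If $\gamma$ is a standard Gaussian vector and $F$ is a smooth Lipschitz map between Euclidean spaces, then
$$\big\||F(\gamma)-\mathbb EF(\gamma)|\big\|_\Omega\ll\big\|\|\nabla F(\gamma)\|_{HS}\big\|_\Omega,$$
with a constant independent of the dimensions. Here $HS$ denotes the Hilbert–Schmidt norm.

**(B)** (Burkholder [1].) If martingale differences $D_n$ satisfy $|D_n|\le a$, and the sum of their conditional variances is always at most $V$, then $\|\sum D_n\|_\Omega\ll V^{1/2}+a$.

## 2. Three lemmas

The first lemma provides a bounded random square root.

**Lemma 3.** *Let $f:\mathbb Z\to\mathbb R$ have finite support, and put $\sigma=\|f\|_2^{1/2}$. There are real random variables $(z_m)_{m\in\mathbb Z}$ with $|z_m|\le4\sigma$ such that, for every finitely supported real sequence $g$ and every $n\in\mathbb Z$,*
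$$\Big\|\sum_m g_mz_m\Big\|_\Omega\ll\sigma\|\hat g\|_4, \tag{1}$$
$$\Big\|\sum_m g_m\big(z_mz_{n-m}-f(n)\big)\Big\|_\Omega\ll\sigma^2\|g\|_2. \tag{2}$$

*Proof.* We may assume $\sigma=1$. As in Krivine's rounding [10], we invert the nonlinearity in advance. Define $u$ by $16e^{-1}\sinh u(n)=f(n)$, so that $\|u\|_2\le1/2$. Let $v$ be the real even sequence with $\hat v=|\hat u|$. For real $g$,
$$\sum_{m,m'}g_mg_{m'}\big(u(m+m')+v(m-m')\big)=\int_{\mathbb T}\big(\overline{\hat u}\,\hat g^2+|\hat u||\hat g|^2\big)\in\big[0,\|\hat g\|_4^2\big].$$
So this kernel is positive semidefinite. (It is the covariance of a Gaussian sequence whose Fourier transform is $\sqrt{\hat u}$ times real white noise.) Its diagonal entries lie in $[0,1]$. Increase them to $1$ and call the resulting matrix $C$. Then
$$0\le\langle Cg,g\rangle\le2\|\hat g\|_4^2,\qquad\sum_{m'}C_{mm'}^2\le2 .$$
Let $Z$ be the centred Gaussian sequence with covariance $C$, and put $z_m=4\sin Z_m$.

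Let $F$ be a trigonometric polynomial in finitely many coordinates, and restrict $C$ to those coordinates. Write $Z=C^{1/2}\gamma$ and apply (G) first to $F$ and then to its gradient. With $b=\mathbb E\nabla F(Z)$, we get
$$\|F(Z)-\mathbb EF(Z)\|_\Omega\ll\langle Cb,b\rangle^{1/2}+\sup\|C^{1/2}(\nabla^2F)C^{1/2}\|_{HS}. \tag{3}$$
Suppose that $H$ is symmetric and its only nonzero entries are $H_{m,\pi m}=a_m$, where $\pi$ is an involution. Then
$$\|C^{1/2}HC^{1/2}\|_{HS}^2=\sum_{m,m'}a_ma_{m'}C_{\pi m,m'}C_{\pi m',m}\le2\|a\|_2^2. \tag{4}$$
Indeed, the symmetric kernel $|C_{\pi m,m'}C_{\pi m',m}|$ has row sums at most $2$, by Cauchy–Schwarz.

For $F=\sum g_mz_m$ the mean is zero, $b=4e^{-1/2}g$, and the Hessian is diagonal with entries $O(|g_m|)$. Since $\|g\|_2\le\|\hat g\|_4$, (3) and (4) give (1).

The function $F=\sum g_mz_mz_{n-m}$ is even in $Z$, so $b=0$. Its Hessian is a sum of two matrices as in (4), with $\pi m=m$ and $\pi m=n-m$, and with entries $O(|g_m|+|g_{n-m}|)$. Hence $\|F-\mathbb EF\|_\Omega\ll\|g\|_2$.

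Finally, $\mathbb Ez_mz_{m'}=16e^{-1}\sinh C_{mm'}$. So $\mathbb Ez_mz_{n-m}-f(n)$ is $O(|v(2m-n)|)$ if $2m\ne n$, and $O(1)$ if $2m=n$. Cauchy–Schwarz now gives (2). ∎

The next lemma is a form of complete mixability (compare [13]). We give a direct proof.

**Lemma 4.** *Let $\rho$ be an absolutely continuous measure of mass $9$ on a compact interval $J$, with density at least $8/|J|$. There is a random sum $\nu$ of nine unit point masses in $J$ such that $\mathbb E\nu=\rho$ and, always, $\int t\,d\nu=\int t\,d\rho$.*

*Proof.* Take $J=[-1,1]$. Write the density as $4+g$, where $g$ is a probability density with mean $m$. Choose $a<m<b$ with joint density proportional to $(b-a)g(a)g(b)$. Put $d=b-a$ and $q=(m-a)/d$. Independently, take $U$ uniform on $[0,1]$ and $W$ uniform on $[-\frac12,\frac12]$. Let $U'$ be the fractional part of $U+q$.

Let $P_0=a$ if $U+q<1$, and $P_0=b$ otherwise. Then $P_0+d(U'-U)=m$. Also $P_0$ has density $g$, because $\int(t-m)_+g=\int(m-t)_+g$. The points
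$$P_1=W+\tfrac d2(U'-\tfrac12),\qquad P_2=-W-\tfrac d2(U-\tfrac12)$$
lie in $J$ and have the same even density $g_1\le1$. Let $P_3$ have density $1-g_1$ on $J$.

Take $P_0$ once, and each of $P_1,P_2,P_3,-P_3$ twice. These nine points have sum $m$ and mean density $g+4g_1+4(1-g_1)=4+g$. ∎

Let $\phi=1_{[0,1]}^{*6}$ and $\Phi=\phi*\phi$. Let $V_\ell$ be the space of splines $\sum_nc_n\Phi(x/\ell-n)$. We recall three standard facts [4]: $V_\ell\subset V_{\ell/2}$; the space $V_\ell$ contains all cubic polynomials; and the twelve integer translates of $\Phi$ that are nonzero on $(0,1)$ are linearly independent there.

So there is a bounded $\psi$ with $\int_0^1\psi(s)\Phi(s-n)\,ds=1_{n=0}$. Define a projection onto $V_\ell$ by
$$S_\ell F(x)=\sum_nc_n(F)\Phi(x/\ell-n),\qquad c_n(F)=\int_0^1F(\ell(n+s))\psi(s)\,ds.$$

**Lemma 5.** *If $F$ has compact support and $F''$ is Lipschitz, then $\ell\sum_n|c_n(F)|^p\ll\|F\|_p^p$ and*
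$$\ell^{-3}\|F-S_\ell F\|_p+\|(F-S_\ell F)'''\|_p\ll\Big(\frac1\ell\int_0^\ell\|\Delta_sF'''\|_p^p\,ds\Big)^{1/p}.$$

*Proof.* The first bound is Hölder's inequality.

On $[n\ell,(n+1)\ell]$, the function $F-S_\ell F$ depends only on the restriction of $F$ to $J=[(n-11)\ell,(n+1)\ell]$. It is unchanged when a cubic is subtracted from $F$. So we may assume that $F,F',F''$ vanish at $n\ell$ and that $F'''$ has mean zero on $J$. The contribution of $[n\ell,(n+1)\ell]$ to the $p$-th power of either term on the left is then
$$\ll\int_J|F'''|^p\le|J|^{-1}\iint_{J^2}|F'''(x)-F'''(y)|^p\,dx\,dy.$$
Sum over $n$ and use $\|\Delta_{12s}F'''\|_p\le12\|\Delta_sF'''\|_p$. ∎

## 3. Proof of Theorem 1

Let $\alpha=\beta/2\in[\frac12,\frac23]$. Let $d\mu=\kappa t^{\alpha-1}dt$ on $(0,\infty)$, with $\kappa$ chosen so that $\mu*\mu([0,x])=cx^\beta$. We shall turn $\mu$ into a sum of unit point masses. Put
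$$X_j=2^j,\quad h_j=X_j^{1-\alpha},\quad R_j=X_j^\alpha,\quad I_j=\lfloor j/400\rfloor,\quad\delta_i=2^{-40i}.$$
Up to constants, $h_j$ and $R_j$ are the spacing and the number of points at scale $X_j$.

We use pairs $(j,i)$ with $j\ge j_0$ and $0\le i\le I_j$, where $j_0\geq 400$ is large in terms of $\alpha$ and $c$. When the pair is understood, we write $X,h,R,\delta$, and put $\ell=2^{-i}h$. Note that $X=hR$, $h\le X^{1/2}\le R$ and $\delta\ge X^{-1/10}$.

Implied constants may depend on $\alpha,c,j_0$. Until §3.6 they do not depend on the large constant $L$ introduced in §3.5.

### 3.1. Reserves

Let $\Lambda(t)=\max(0,1-|t|)$ and $D=X^{3/4}$. For $i\ge1$ define the window $w=w_{j,i}$ by
$$w(t)=\Lambda\Big(\frac{t-X/2}{\delta X}-3\Big)+\Lambda\Big(\frac{t-9X/4}{2X}\Big)\sum_{n\in\mathbb Z}\Lambda\Big(\frac{t-nD}{\delta D}-3\Big).$$
It consists of one long bump and a comb. Put $w_m=w(m\ell)$.

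Both $\Lambda$ and its periodization here are, up to translation, positive definite with value $1$ at the origin. So $w$ is the Fourier transform of a measure of total variation at most $2$. Hence
$$\|\widehat{(w_mg_m)}\|_4\le2\|\hat g\|_4 \tag{5}$$
for every finitely supported $g$. Moreover,
$$N(n):=\sum_mw_mw_{n-m}\gg\delta^2X/\ell\qquad(0.9X\le n\ell\le4.1X). \tag{6}$$
To see this, let $m\ell$ run over the middle half of the long bump. Since $\ell=o(\delta D)$ and $D=o(\delta X)$, the comb is $\gg1$ at $(n-m)\ell$ for a proportion $\gg\delta$ of these $m$.

Cut $(0,\infty)$ into consecutive intervals of $\mu$-mass $9000$. Let $U_{j,i}$ be the union of those that come within distance $6h$ of the support of $w_{j,i}$. Then $U_{j,i}\subset[X/5,5X]$ and
$$U_{j,i}\subset\big(X/2+[\delta X,5\delta X]\big)\cup\big(D\mathbb Z+[\delta D,5\delta D]\big).$$
For fixed $j$, the sets of each of these two kinds are disjoint as $i$ varies. A point lies in $[X_j/5,5X_j]$ for at most five values of $j$. Thus every point lies in at most ten of the sets $U_{j,i}$.

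Define the *reserves* $\mu_{j,i}=10^{-3}\mu|_{U_{j,i}}$ for $i\geq1$. The $\mu_{j,i}$-mass of each component of $U_{j,i}$ is a multiple of $9$.

The remaining measure $\mu_*=\mu-\sum_{j}\sum_{i\ge1}\mu_{j,i}$ lies between $0.99\mu$ and $\mu$. Cut it into consecutive intervals (*cells*) of mass $9$. Let $\mu_{j,0}$ be its restriction to the cells with left endpoint in $[X_j,2X_j)$. For every $i\ge0$, the measure $\mu_{j,i}$ is supported in $[X/5,5X]$ and has mass $O(\delta R)$.

### 3.2. The procedure

First replace $\mu_*$, on each of the finitely many cells starting below $X_{j_0}$, by nine unit masses at its barycentre.

Then perform rounds $\tau=j_0,j_0+1,\dots$. In round $\tau$, go through the pairs $(j,i)$ with $j+i=\tau$, in any order, and do the following.

**Correction** (only if $i\ge1$). Replace $\mu_{j,i}$ by $\mu_{j,i}+Y''dt$. The function $Y\in C^4$, chosen in §3.5, is supported in $U_{j,i}$ and satisfies
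$$|Y|\le h,\qquad|Y'|\le1,\qquad|Y''|\le\tfrac1{100}\,d\mu_{j,i}/dt. \tag{7}$$
This preserves the mass of each component. For $i=0$ put $Y=0$.

**Rounding.** Cut $\mu_{j,i}+Y''dt$ into cells of mass $9$, component by component. Each cell has length $\asymp h$, and the density varies on it by a factor less than $9/8$. Replace the measure on each cell by an outcome of Lemma 4, chosen in §3.4.

At every moment the current measure is positive and has the form $\mu+\Xi''$, where $\Xi$ is Lipschitz. During round $\tau$, the function $\Xi$ is supported in $[0,5X_\tau]$. We take $\Xi'$ to be right-continuous.

Rounding a cell preserves its mass and first moment. It therefore adds to $\Xi$ a function $Z$ supported on that cell, with $|Z|\ll h$, $|Z'|\ll1$ and $|Z''|(\mathbb R)\le18$. By (7), bounded overlap and positivity, we always have
$$|\Xi(t)|\ll(1+t)^{1-\alpha},\qquad|\Xi'(t)|\ll1,\qquad|\Xi''|([0,t])\ll(1+t)^\alpha. \tag{8}$$

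Put $P=\Xi*\Xi$. Then $P'''(x)=\Xi''*\Xi''([0,x])$ is the quadratic part of the counting error, and our aim is to bound it.

We write the change in $P$ caused by a rounding step as $F$. We write the change caused by a correction step as $F-B_{j,i}$, where $B_{j,i}$ is a function, defined in §3.5, that we wish to cancel. In both cases we call $F$ the *noise* of the step.

### 3.3. Measuring the noise

Choose a smooth $\chi$ supported in $[1,4]$ with $\sum_{j\in\mathbb Z}\chi(x/2^j)=1$ for $x>0$. Put $\chi_j(x)=\chi(x/X_j)$. Define
$$\|F\|_{(j)}=\frac1{R^{1/2}X^{1/p}}\left[\sum_{d=0}^3h^{d-3}\|F^{(d)}\|_p+\Big(\frac1h\int_0^h\frac{\|\Delta_sF'''\|_p^p}{(s/h+1/R)^{p/4}}\,ds\Big)^{1/p}\right].$$
Since $1/R\le2^{-i}$ and $\frac14-\frac1p>\frac15$, Lemma 5 gives
$$\ell^{-3}\|F-S_\ell F\|_p+\|(F-S_\ell F)'''\|_p\ll2^{-i/5}R^{1/2}X^{1/p}\|F\|_{(j)}. \tag{9}$$

We shall maintain the following property, for a constant $C_0$ independent of $L$.

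**(N)** *The noise $F$ of each step belonging to $(j,i)$ is supported in $[X_j/5,10X_{j+i}]$, and $\|\chi_{j'}F\|_{(j')}\le C_016^{-i}$ for all $j'\ge j_0$.*

Each step is a random experiment, performed after the outcomes of all earlier steps have been fixed. We select its outcome with the next lemma.

**Lemma 6.** *Let $F$ be a random function supported in $[X_j/5,10X_{j+i}]$, with $F''$ Lipschitz. Suppose that for all $x$, all $s>0$ and $0\le d\le3$,*
$$\|F^{(d)}(x)\|_\Omega\le\varepsilon h^{3-d}R^{1/2},\qquad\|\Delta_sF'''(x)\|_\Omega\le\varepsilon R^{1/2}(s/h+1/R)^{1/4}. \tag{10}$$
*Then some outcome satisfies $\|\chi_{j'}F\|_{(j')}\ll2^i\varepsilon$ for all $j'\ge j_0$.*

*Proof.* Only $j-4\le j'\le j+i+3$ matter. For these, $h\ll h_{j'}\ll2^ih$ and $R\ll R_{j'}\ll2^iR$. So (10) holds with $h_{j'},R_{j'},O(2^{i/4}\varepsilon)$ in place of $h,R,\varepsilon$.

By Leibniz's rule and the bounds $|\chi_{j'}^{(d)}|\ll h_{j'}^{-d}$, the same is true of $\chi_{j'}F$ for $s\le h_{j'}$. Fubini's theorem gives $\mathbb E\|\chi_{j'}F\|_{(j')}\ll2^{i/4}\varepsilon$. Now sum over the at most $i+8$ values of $j'$. ∎

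### 3.4. The rounding step

Let the cells be $J_1,\dots,J_M$, where $M\ll\delta R$. Apply Lemma 4 independently on each. This adds independent mean-zero functions $Z_1,\dots,Z_M$ to $\Xi$. With $\Xi_n=\Xi+Z_1+\dots+Z_n$, the noise is
$$F=2\sum_n\Xi_{n-1}*Z_n+\sum_nZ_n*Z_n .$$
The intervals $J_n+J_n$ have disjoint interiors. So the $d$-th derivative of the second sum is $O(h^{3-d})$ for $d\le3$.

The first sum is a martingale. By (8), $|(\Xi_{n-1}*Z_n)^{(d)}|\ll2^ih^{3-d}$ for $d\le3$. Since $\delta R\ge1$, (B) gives
$$\|F^{(d)}(x)\|_\Omega\ll2^ih^{3-d}(\delta R)^{1/2}.$$

For $\Delta_sF'''(x)$ the martingale differences are
$$D_n=2\int\Delta_s\Xi_{n-1}'(x-t)\,dZ_n''(t)=O(1).$$
Let $\lambda=|\Xi''|+\sum_n|Z_n''|$, a measure of mass $O(2^iR)$. The nine points in $J_n$ have mean density $O(1/h)$. So the conditional variance of $D_n$ is
$$\ll\frac1h\int_{J_n}|\Delta_s\Xi'_{n-1}(x-t)|^2\,dt\ll\frac1h\int_{J_n}\lambda\big((x-t,x-t+s]\big)\,dt .$$
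The sum of these variances is always $O(2^iRs/h)$. It is also $O(\delta R)$. Taking the geometric mean and applying (B), we obtain
$$\|\Delta_sF'''(x)\|_\Omega\ll2^iR^{1/2}(\delta s/h)^{1/4}+1 .$$
As $1\le R^{1/2}(\delta/R)^{1/4}$, (10) holds with $\varepsilon\ll2^i\delta^{1/4}=2^{-9i}$. Lemma 6 supplies an outcome satisfying (N).

This fixes $C_0$. The only bounds on earlier steps that we used were those in (8), so $C_0$ is independent of $L$.

### 3.5. The correction step

**The function to be cancelled.** Let $F_\tau$ be the sum of the initial $P$ and all the noise from rounds up to $\tau$. Put
$$K_{j,0}=0,\qquad K_{j,i}=\chi_jF_{j+i-1}\quad(i\ge1).$$
Thus $K_{j,i}$ is known at the start of round $j+i$.

Noise from a pair $(j',i')$ in round $\tau$ can meet $[X_j,4X_j]$ only if $\tau\ge j-3$ and $j'\le j+4$. The latter condition means $i'\ge\tau-j-4$. Hence (N), applied to the earlier rounds, gives
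$$\|K_{j,i}-K_{j,i-1}\|_{(j)}\ll16^{-i},\qquad\|K_{j,i}\|_{(j)}\ll1\qquad(i\ge1). \tag{11}$$

For $1\le i\le I_j$ define the spline
$$T_{j,i}=S_\ell K_{j,i}-S_{2\ell}K_{j,i-1}=\sum_nc_n\Phi(x/\ell-n).$$
Here $c_n=0$ unless $0.9X\le n\ell\le4.1X$. By (9) and (11),
$$\|T_{j,i}\|_p\ll2^{-i/5}\ell^3R^{1/2}X^{1/p}.$$
Since $X/\ell=2^iR$, Lemma 5 gives
$$\sum_n|c_n|^p\ll2^iR\,\big(2^{-i/5}\ell^3R^{1/2}\big)^p.$$

Let $L\ge1$ be a large constant, and put $\Theta=L2^{-i/10}\ell^3R^{1/2}$. Define
$$b_n=c_n1_{|c_n|>\Theta},\qquad B_{j,i}=\sum_nb_n\Phi(x/\ell-n).$$
The part we keep satisfies
$$\|(T_{j,i}-B_{j,i})'''\|_\infty\ll L2^{-i/10}R^{1/2}. \tag{12}$$
The part to be cancelled is very small. Indeed $\sum b_n^2\le\Theta^{2-p}\sum|c_n|^p$ and $p=10^4$, so
$$\|b\|_2\ll L^{-2}2^{-400i}\ell^3R. \tag{13}$$

**Its square root.** Put $f(n)=-b_n/(\ell N(n))$ when $b_n\ne0$, and $f(n)=0$ otherwise. By (6) and (13),
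$$\sigma=\|f\|_2^{1/2}\ll L^{-1}2^{-160i}h. \tag{14}$$
Take $(z_m)$ from Lemma 3 and set
$$Y(t)=\sum_mw_mz_m\phi(t/\ell-m).$$
This function is supported in $U_{j,i}$, and $|Y^{(d)}|\ll\sigma\ell^{-d}$ for $d\le4$. So (7) holds for every outcome if $L$ is large.

The noise is
$$F=2\,\Xi*Y+(Y*Y+B_{j,i}),$$
and it has the support required in (N). We estimate the derivatives of order $0\le d\le4$ of its two terms.

**The quadratic term.** By the choice of $f$,
$$(Y*Y+B_{j,i})(x)=\ell\sum_n\Phi(x/\ell-n)\sum_mw_mw_{n-m}\big(z_mz_{n-m}-f(n)\big).$$
At most twelve values of $n$ contribute at each $x$. By (2) and (14),
$$\|(Y*Y+B_{j,i})^{(d)}(x)\|_\Omega\ll\ell^{1-d}\sigma^2(X/\ell)^{1/2}\ll L^{-1}2^{-150i}h^{3-d}R^{1/2}. \tag{15}$$

**The cross term.** We first bound $\|\hat\Xi\|_4^2=\|P\|_2$. The current $P$ is the initial $P$, plus all earlier noise, minus all earlier functions $B_{j',i'}$.

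On $[0,2X_{j_0}]$, we have $P=O(1)$ by (8). On $[2X_{j_0},\infty)$, (N) and Hölder's inequality show that the noise from a pair $(j',i')$ in round $\tau'$ has $L^2$ norm $O(16^{-i'}h_{\tau'}^{7/2}R_{\tau'})$. By (13), $\|B_{j',i'}\|_2$ satisfies the same bound. Summing over $i'$ and $\tau'\le j+i$ gives $\|P\|_2\ll h_{j+i}^{7/2}R_{j+i}$. Hence
$$\|\hat\Xi\|_4\ll2^{2i}h^{7/4}R^{1/2}.$$

Now $(\Xi*Y)^{(d)}(x)=\ell^{-d}\sum_mw_mg_mz_m$, where
$$g_m=\int\phi^{(d)}(t/\ell-m)\,\Xi(x-t)\,dt=\int_{\mathbb R}\widehat{\phi^{(d)}}(y)\,\hat\Xi(y/\ell)\,e(xy/\ell)\,e(-my)\,dy .$$
Thus $g$ is the sequence of Fourier coefficients of the periodization of $\widehat{\phi^{(d)}}(y)\hat\Xi(y/\ell)e(xy/\ell)$. Since $|\widehat{\phi^{(d)}}(y)|\ll(1+|y|)^{-2}$, Minkowski's inequality gives
$$\|\hat g\|_4\ll\ell^{1/4}\|\hat\Xi\|_4\ll2^{2i}h^2R^{1/2}.$$
By (1), (5) and (14),
$$\|(\Xi*Y)^{(d)}(x)\|_\Omega\ll\ell^{-d}\sigma\,2^{2i}h^2R^{1/2}\ll L^{-1}2^{-150i}h^{3-d}R^{1/2}. \tag{16}$$

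Estimates (15) and (16) imply (10) with $\varepsilon\ll L^{-1}2^{-150i}$. For the increment bound, use $d=4$ when $s\le h$ and $d=3$ when $s>h$.

None of the implied constants depends on $L$, $j$ or $i$. We can therefore fix $L$ so large that (7) holds and Lemma 6 gives an outcome satisfying (N), at every correction step. This completes the induction.

### 3.6. Conclusion

Only finitely many steps affect any bounded interval. So the procedure converges to a measure $\nu=\mu+\Xi''$ which is a sum of unit point masses and satisfies (8). Let $K_{j,\infty}=\lim_iK_{j,i}$, and put
$$W_j=K_{j,\infty}-S_{2^{-I_j}h_j}K_{j,I_j}.$$
The sum of the $T_{j,i}$ over $i$ telescopes. Hence on $[2X_{j_0},\infty)$,
$$P=\sum_{j\ge j_0}\Big(W_j+\sum_{i=1}^{I_j}(T_{j,i}-B_{j,i})\Big),$$
and the $j$-th term is supported in $[X_j/2,5X_j]$.

By (12), the third derivative of the inner sum is $O(R_j^{1/2})$. By (9) and (11),
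$$\|W_j'''\|_p\ll2^{-I_j/5}R_j^{1/2}X_j^{1/p}.$$
So the set where $|W_j'''|>R_j^{1/2}$ has measure $O(X_j^{1-p/2000})=O(X_j^{-4})$. Therefore $P'''(x)\ll x^{\alpha/2}$ outside a set of finite measure.

For almost every $x$,
$$\nu*\nu([0,x])=cx^\beta+2\kappa\int_0^xt^{\alpha-1}\Xi'(x-t)\,dt+P'''(x).$$
Split the integral at $H=x^{1-\alpha}$ and integrate by parts on $[H,x]$. By (8), it is $O(H^\alpha)=O(x^{\alpha/2})$. Thus
$$\nu*\nu([0,x])=cx^\beta+O(x^{\beta/4}) \tag{17}$$
outside a set of finite measure.

For large $x$, both $(x-1,x)$ and $(x,x+1)$ contain points where (17) holds. The left side is monotone, and $x^{\beta-1}\le x^{\beta/4}$ because $\beta\le4/3$. Hence (17) holds for all large $x$.

Finally, write $\nu$ as the sum of unit masses at $t_1\le t_2\le\cdots$. Since $\Xi'$ is bounded, $\nu(J)\le|J|+O(1)$ for every interval $J$. So $t_n-t_m\ge n-m-O(1)$ for $n\ge m$. The integers
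$$a_n=\max_{m\le n}\big(\lceil t_m\rceil+n-m\big)$$
are strictly increasing, and $0\le a_n-t_n\le C$ for some constant $C$. For $A=\{a_n\}$ we have
$$\nu*\nu([0,x-2C])\le r_2(A,x)\le\nu*\nu([0,x]).$$
Theorem 1 now follows from (17). ∎

## 4. Proof of Theorem 2

The notation of §3 is no longer in force, and now $\alpha=\beta/k\in(0,1)$.

The coefficient $[z^n](1-z)^{-1-\gamma}$ is $O((1+n)^\gamma)$ for every real $\gamma$. For $\gamma>-1$ it has an asymptotic expansion in $n^\gamma,n^{\gamma-1},\dots$ with positive leading coefficient. So there is a real polynomial $B$ with $B(0)>0$ and
$$[z^n](1-z)^{-1-\beta}B(1-z)=cn^\beta+O(1).$$
Let $Q$ be the Taylor polynomial of degree $k$ of $B^{1/k}$ at $0$, and put
$$G(z)=(1-z)^{-\alpha}Q(1-z)=\sum_{n\ge0}\mu(n)z^n.$$
Then $\mu(n)\sim\kappa n^{\alpha-1}$ for some $\kappa>0$, and
$$[z^n]\,G(z)^k/(1-z)=cn^\beta+O(1). \tag{18}$$

### 4.1. Part (a)

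We follow Yan's argument [16], retaining both bounds from its dichotomy. Suppose that $r_k(A,n)=cn^\beta+o(n^\theta)$, and let $F(z)=\sum_{a\in A}z^a$. By (18),
$$F^k=G^k+(1-z)D,\qquad D(z)=\sum E_nz^n,\quad E_n=o(n^\theta).$$
Thus $W:=\sum E_n^2e^{-n/N}=o(N^{1+2\theta})$ as $N\to\infty$.

Let $z_u=e^{-u/N+it}$ for $1\le u\le2$. Put
$$\Delta(t)=F(z_1)-F(z_2),\qquad M(t)=\max_u|D(z_u)|.$$
Since $M\le|D(z_1)|+\int_1^2|\partial_uD(z_u)|\,du$, Parseval's identity gives $\int_{-\pi}^\pi M^2\ll W$.

Let $T=\lambda N^{\alpha-1}$, with $\lambda$ a large constant. For $|t|\le T$ put $d=1/N+|t|$. For large $N$ we have $d\le 2T$ and
$$|1-z_u|\asymp d,\qquad |G(z_u)|\asymp d^{-\alpha},\qquad |G'(z_u)|\ll d^{-1-\alpha}.$$

If $d^{1+\beta}M$ is below a small constant, then by continuity
$$F=\omega G\big(1+(1-z)D/G^k\big)^{1/k}$$
along the segment $\{z_u\}$, with a single root of unity $\omega$. This gives $|\Delta|\ll N^{-1}d^{-1-\alpha}+d^{1+(k-1)\alpha}M$. Otherwise $|F(z_u)|^k\ll dM$, and so $|\Delta|\ll(dM)^{1/k}$.

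The ratio of $d^{1+(k-1)\alpha}M$ to $(dM)^{1/k}$ is $(d^{1+\beta}M)^{1-1/k}$. So in both cases
$$|\Delta|\ll N^{-1}d^{-1-\alpha}+\min\big(d^{1+(k-1)\alpha}M,\ (dM)^{1/k}\big).$$
Integrating, and using Hölder's inequality for the last term, we get
$$\int_{-T}^T|\Delta|^2\ll N^{2\alpha-1}+\min\big(T^{2+2(k-1)\alpha}W,\ T^{1+1/k}W^{1/k}\big). \tag{19}$$

On the other hand, $\Delta(t)=\sum_{a\in A}b_ae^{iat}$ with $b_a=e^{-a/N}-e^{-2a/N}\ge0$. The function $(1-|t|/T)_+$ has nonnegative Fourier transform, so
$$\int_{-T}^T|\Delta|^2\ge T\sum_{a\in A}b_a^2=T\big(F(e^{-2/N})-2F(e^{-3/N})+F(e^{-4/N})\big)\gg TN^\alpha .$$
Here we used $F(e^{-u/N})\sim Q(0)(N/u)^\alpha$, which holds since $\theta<\beta$, and the strict convexity of $u^{-\alpha}$.

For large $\lambda$ the first term on the right of (19) is absorbed. The two remaining bounds give
$$W\gg N^{1+2(k-1)\alpha(1-\alpha)}\quad\text{and}\quad W\gg N^{1+(k-1)\alpha}.$$
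So $W\gg N^{1+2\theta}$, a contradiction. ∎

### 4.2. Part (b)

We round $\mu$ block by block, and pass the moments of each rounding error on to the next block, as in sigma–delta quantization [3].

**Construction.** For a large constant $L$, put
$$t_n=\lceil(Ln)^{1/\alpha}\rceil,\qquad J_n=[t_n,t_{n+1})\cap\mathbb Z,\qquad h_n=|J_n|.$$
Uniformly in $L$ we have $h_{n+1}\asymp h_n$. For $n\ge1$, we have $\mu\asymp L/h_n$ and $\mu\le1/2$ on $J_n$.

Let $\rho_0=\mu1_{J_0}$. Since $\mu(a)\in[0,1]$ for all but finitely many $a$, there is $\nu_0:J_0\to\{0,1\}$ such that the partial sums of $\nu_0-\rho_0$ are $O(1)$, uniformly in $L$.

For $n\ge1$, given $\rho_n:J_n\to[0,1]$, take a fresh uniform variable $U_n\in[0,1)$ and put
$$\nu_n(a)=\Big\lfloor U_n+\sum_{b\le a}\rho_n(b)\Big\rfloor-\Big\lfloor U_n+\sum_{b<a}\rho_n(b)\Big\rfloor\in\{0,1\}.$$
Then $\nu_n-\rho_n$ has conditional mean zero, and its partial sums are bounded by $1$.

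For every $n\ge0$, partial summation shows that the moments of $\nu_n-\rho_n$ against $((a-t_{n+1})/h_{n+1})^l$, for $0\le l\le k+1$, are $O(1)$. Let $q_n$ be the polynomial of degree at most $k+1$, restricted to $J_{n+1}$, with the same moments.

The Gram matrix of these monomials on $J_{n+1}$ is $h_{n+1}$ times a matrix close to the invertible Hilbert matrix. So $|q_n|\ll1/h_{n+1}$, and we may fix $L$ so large that $|q_n|\le\mu$ on $J_{n+1}$. Continue the construction with $\rho_{n+1}=\mu1_{J_{n+1}}-q_n$, which takes values in $[0,1]$.

Define $A$ by $1_A=\sum\nu_n$, and put $\xi_n=\nu_n-\rho_n-q_n$. Then $\xi:=1_A-\mu=\sum\xi_n$. Each $\xi_n$ is supported on $J_n\cup J_{n+1}$, has $\ell^1$ norm $O(1)$, and annihilates polynomials of degree at most $k+1$. For $n\ge1$ the $\xi_n$ are martingale differences.

**Estimates.** Let $K_j(x)=[z^x]\,G^{k-j}/(1-z)$, which is zero for $x<0$. By (18), for $x\in\mathbb N$,
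$$r_k(A,x)=cx^\beta+O(1)+\sum_{j=1}^k\binom kj(K_j*\xi^{*j})(x).$$

Fix $j$ and put $\gamma=(k-j)\alpha$. Then $|K_j(x)|\ll(1+|x|)^\gamma$, and the $(k+2)$-th difference of $K_j$ is $O((1+|x|)^{\gamma-k-2})$. For $1\le l\le k$ it follows that
$$|K_j*\xi_n^{*l}(x)|\ll h_n^\gamma\big(1+|x-lt_n|/h_n\big)^{-2}.$$
Here we use the trivial bound when $|x-lt_n|\ll h_n$, and the discrete Taylor formula otherwise.

Let $X$ be a large power of $2$, and put $h=X^{1-\alpha}$ and $R=X^\alpha$. For $x\le X$, only the indices $n\le N$ matter, where $N\asymp R$. Summing the last bound gives
$$\sum_{n\le N}|K_j*\xi_n^{*l}(x)|\ll h^\gamma. \tag{20}$$

Let $S_n=\xi_0+\dots+\xi_n$ and $S_{-1}=0$. We claim that for $1\le l\le j$, with probability $1-O(1/X)$,
$$\max_{n\le N}\max_{x\le X}|K_j*S_n^{*l}(x)|\le C_l\,h^\gamma(R\log X)^{(l-1)/2} \tag{21}$$
for suitable constants $C_l$. For $l=1$ this follows from (20). For $l\ge2$, write
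$$S_n^{*l}=\sum_{m\le n}\Big(l\,S_{m-1}^{*(l-1)}*\xi_m+\sum_{s=2}^{l-1}\binom lsS_{m-1}^{*(l-s)}*\xi_m^{*s}+\xi_m^{*l}\Big)$$
and convolve with $K_j$.

The last terms contribute $O(h^\gamma)$, by (20). The middle terms, present only when $l\ge3$, contribute $O(Rh^\gamma(R\log X)^{(l-3)/2})$ by induction.

The first terms form a martingale. Discard the $m$-th increment whenever $S_{m-1}$ violates the bound in (21) for $l-1$. This is a predictable modification, and with probability $1-O(1/X)$ it changes nothing. The remaining increments are $O(h^\gamma(R\log X)^{(l-2)/2})$. Azuma's inequality and a union bound over $n$ and $x$ now prove (21).

By the Borel–Cantelli lemma, almost surely for all large powers of two $X$,
$$\max_{x\in\mathbb N,\ x\le X}|r_k(A,x)-cx^\beta|\ll\sum_{j=1}^kX^{(k-j)\alpha(1-\alpha)}(X^\alpha\log X)^{(j-1)/2}.$$
If $\alpha<1/2$, the term $j=1$ dominates and equals $X^\theta$. If $\alpha\ge1/2$, the term $j=k$ dominates and equals $X^\theta(\log X)^{(k-1)/2}$. ∎
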